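# Kac–Moody modules at the critical level descend from opers to local systems

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathfrak g$ be a simple complex Lie algebra, $G$ the corresponding simply connected group, and $\check G$ its Langlands dual, which is of adjoint type. By a theorem of Feigin and Frenkel [FF], the center of the completed enveloping algebra of $\hat{\mathfrak g}$ at the critical level is the algebra of functions on the ind-scheme $\mathrm{Op}(D^\times)$ of $\check{\mathfrak g}$-opers on the formal punctured disc. Each oper $\chi$ therefore singles out an abelian category $\hat{\mathfrak g}_{\rm crit}\text{-mod}_\chi$ of discrete modules, on which the loop group $G((t))$ acts.

An oper consists of a $\check G$-local system and a reduction to a Borel subgroup. The local geometric Langlands correspondence proposed by Frenkel and Gaitsgory in [FG] rests on the prediction that this category forgets the reduction. We prove that prediction for every $\mathfrak g$, for opers with arbitrary singularities, and in families.

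**0.1.** The prediction appears in [FG, Sect. 0.5] in two forms. The first says that $\hat{\mathfrak g}_{\rm crit}\text{-mod}_\chi$, with its loop group action, depends only on the local system $\sigma(\chi)$ underlying $\chi$. The second, called there the meta-conjecture, says that all of $\hat{\mathfrak g}_{\rm crit}\text{-mod}$ is pulled back from a category over the stack $\mathrm{LocSys}_{\check G}(D^\times)$.

A category over a stack, in the sense of [Ga], assigns to each $R$-point an $R$-linear abelian category, compatibly with base change. An $R$-point of $\mathrm{LocSys}_{\check G}(D^\times)$ gives a $\check G$-torsor with connection on $\operatorname{Spec}R((t))$. For an $R$-point $\chi$ of $\mathrm{Op}(D^\times)$, an object of $\hat{\mathfrak g}_{\rm crit}\text{-mod}_\chi$ is an $R$-module with a commuting discrete action of $\hat{\mathfrak g}_{\rm crit}$ in which the center acts through $\chi$. Harish-Chandra actions of $G((t))$ are understood as in [FG, Sect. 22.1].

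**Main Theorem 0.1.1.** *There exist a category $\mathcal C$ over $\mathrm{LocSys}_{\check G}(D^\times)$, with a fiberwise Harish-Chandra action of $G((t))$ at the critical level, and an equivalence*
$$\hat{\mathfrak g}_{\rm crit}\text{-mod}\ \simeq\ \mathcal C\underset{\mathrm{LocSys}_{\check G}(D^\times)}\times \mathrm{Op}(D^\times)$$
*of categories over $\mathrm{Op}(D^\times)$ with such an action. That is, for all $R$-points $\chi$ there are $G((t))$-equivariant equivalences $\hat{\mathfrak g}_{\rm crit}\text{-mod}_\chi\simeq\mathcal C_{\sigma(\chi)}$, compatible with base change.*

**Corollary 0.1.2.** *Every isomorphism $\sigma(\chi)\simeq\sigma(\chi')$ induces a $G((t))$-equivariant equivalence $\hat{\mathfrak g}_{\rm crit}\text{-mod}_\chi\simeq\hat{\mathfrak g}_{\rm crit}\text{-mod}_{\chi'}$, compatibly with composition. Thus the isomonodromy groupoid acts on $\hat{\mathfrak g}_{\rm crit}\text{-mod}$, and $\operatorname{Aut}\sigma(\chi)$ acts on $\hat{\mathfrak g}_{\rm crit}\text{-mod}_\chi$.*

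Every $\check G$-local system over $\mathbb C((t))$ has an oper structure [FZ]. So every fiber of $\mathcal C$ at a $\mathbb C$-point is a category of Kac–Moody modules.

**0.2.** We deduce this from an isomorphism of vertex algebras. Let $\mathcal A$ be a vertex algebra with an algebraic action of $\check G$. Let $\sigma$ be a $\check G$-torsor with connection over a commutative differential algebra $S$. Then $\mathrm{Fun}(\sigma)$ is a differential algebra, hence a commutative vertex algebra, and we put
$$\mathcal A_\sigma=(\mathrm{Fun}(\sigma)\otimes\mathcal A)^{\check G}.$$
The center $\mathfrak z$ of the vacuum vertex algebra $\mathbb V_{\rm crit}$ is the algebra of functions on regular opers. It therefore carries a universal torsor with connection $\sigma_{\rm univ}$.

**Main Theorem 0.2.1.** *There exist:*

- *a positive definite even unimodular lattice whose vertex algebra $F$ contains currents of $\mathfrak g$ of level one;*
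- *a vertex algebra $\mathcal A$ with an algebraic action of $\check G$ and with $\check G$-invariant currents of $\mathfrak g$, whose non-negative modes integrate to $G[[t]]$;*
- *a $\mathfrak z$-linear isomorphism of vertex algebras*
$$\mathbb V_{\rm crit}\otimes F\simeq\mathcal A_{\sigma_{\rm univ}}$$
*taking the diagonal currents to the currents of $\mathcal A$.*

Tensoring with $F$ does not change the category of modules. On the other hand, $\mathcal A_\sigma$ is defined for every local system. We take $\mathcal C_\sigma$ to be its category of modules at the puncture.

**0.3.** Let us explain the proof. Moving the level away from the critical value makes the Lie algebroid of infinitesimal isomonodromy act on $\mathbb V_{\rm crit}$. This action neither commutes with $\hat{\mathfrak g}$ nor integrates. We repair both defects by lifting $\mathfrak z$ to a subalgebra $W$ of the deformation of $\mathbb V_{\rm crit}\otimes F$, which commutes with the diagonal currents and has a large commutant. The algebra $\mathcal A$ then consists of horizontal sections.

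If $\mathfrak g$ is simply laced, $W$ is the Goddard–Kent–Olive coset. In the other types that coset is too large, and most of our work goes into finding $W$. We enlarge the lattice and compute the coset by a semi-infinite complex. We then conjugate the differential so that its leading terms become the screening operators of a principal $W$-algebra.

**0.4.** For regular opers, independence of $\chi$ follows from the localization conjecture of [FG]. That conjecture was proved for Iwahori-equivariant objects in [FG2], in rank one by Raskin [Ra], and in general by Raskin and Yang [RY]. For nilpotent singularities, the Iwahori-monodromic derived category is described in [FG3]. For toral irregular types, Yi [Yi] relates central characters to local systems. None of these results is used below.

Several ideas come from the theory of vertex algebras.

- The coset realization of simply laced $W$-algebras is due to [GKO] and [ACL].
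- Creutzig and Gaiotto [CG], and Frenkel and Gaiotto [FGa], predicted that limits of their kernel vertex algebras can be coupled to flat connections. Their compositions of junctions suggested our lattice. Its prototype is the pair of Virasoro algebras inside the product of the Neveu–Schwarz algebra with a fermion, as in [BBFLT].
- Feigin and Lentner studied a limit of the simply laced coset [FL1]. They also constructed $\mathcal A_\sigma$ for regular connections and recovered the group action from a Poisson structure [FL2]. Iwane [Iw] studies modules twisted by connections.
- Conjugating a BRST differential with coefficients in an integrable vertex algebra is the method of [ACF].
- The automorphism used in Sect. 5.6 is a version of Li's $\Delta$-operator [Li].

We do not prove the further properties that [FG] expects of $\mathcal C$, such as compatibility with the global correspondence. Nor do we claim that $\mathcal C$ is unique.

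**0.5.** Part I constructs $W$. Part II derives the Main Theorems.

We fix the following notation.

- The invariant form is normalized so that long roots have square length $2$. It identifies $\mathfrak h$ with $\mathfrak h^*$.
- The lacing number is $r$, and the rank is $\mathrm{rk}$. The root, weight, coroot and coweight lattices are $Q,P,Q^\vee,P^\vee$.
- We put $\mathsf O=\mathbb C[[\hbar]]$, $\mathsf K=\mathbb C((\hbar))$ and $\kappa=\hbar/(1+r\hbar)$.
- $\mathbb V_\hbar$ is the vacuum vertex algebra over $\mathsf O$ whose level exceeds the critical one by $\hbar$.
- Generalized eigenspaces in finite free $\mathsf O$-modules refer to eigenvalues modulo $\hbar$.
- $T$ is the translation operator.
- The symbol $[\mathrm P]$ is $1$ if the statement $\mathrm P$ holds and $0$ otherwise.

# Part I. A deformation of the center

In Sect. 1 we define a lattice and prove some inequalities in it. In Sect. 2 we prove two vanishing statements for semi-infinite cohomology. In Sect. 3 we use them to deform the differential, and in Sect. 4 we obtain $W$.

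## 1. The lattice

**1.1.** Let $I_l$ and $I_s$ index the long and short simple roots, all roots being long if $r=1$. Let $A_{ij}$ be $2$ if $i=j$, $-1$ if $i$ and $j$ are adjacent, and $0$ otherwise.

Let $\Lambda_0$ have basis $\gamma_i,\ \delta_i^a,\ y_j^b$, where $i\in I_l$, $j\in I_s$, $1\le a\le r-1$ and $0\le b\le r-1$. The form is
$$(\gamma_i,\gamma_{i'})=A_{ii'},\qquad (y_j^b,y_{j'}^{b'})=[b=b']A_{jj'},\qquad(\gamma_i,y_j^b)=A_{ij},$$
$$(\delta_i^a,\delta_{i'}^{a'})=[a=a']A_{ii'},\qquad(\delta_i^a,\gamma_{i'})=0,\qquad(\delta_i^a,y_j^b)=([b=0]-[b=a])A_{ij}.$$

The $\gamma_i$ and $y_j^b$ are the simple roots of a simply laced algebra $\tilde{\mathfrak g}$, and $\mathfrak g$ is the fixed subalgebra of a diagram automorphism of $\tilde{\mathfrak g}$. Accordingly $\mathfrak h$ embeds isometrically in $\Lambda_0\otimes\mathbb C$ by $\check\alpha_i=\gamma_i$ and $\check\alpha_j=\sum_by_j^b$. The orthogonal projection $\mathrm{wt}$ onto $\mathfrak h$ sends $\gamma_i,\ y_j^b,\ \delta_i^a$ to $\alpha_i,\ \alpha_j,\ 0$.

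A second basis of $\Lambda_0$ is given by
$$\beta_i=\gamma_i+\sum_a\delta_i^a,\quad\eta_i^a=-\delta_i^a\quad(i\in I_l),\qquad\qquad\beta_j=y_j^0,\quad\eta_j^a=y_j^a-y_j^0\quad(j\in I_s).$$
For all $i,j$ one checks that
$$\mathrm{wt}\,\beta_i=\alpha_i,\qquad\mathrm{wt}\,\eta_i^a=0,\qquad(\beta_i,\beta_j)=r(\alpha_i,\alpha_j),\qquad(\beta_i,\eta_j^a)=-(\alpha_i,\check\alpha_j).\tag{1.1}$$
If $r>1$, one also has
$$(\eta_i^a,\eta_j^b)=[a=b]A_{ij}+\frac{(\check\alpha_i,\check\alpha_j)-A_{ij}}{r-1}.$$

For $\mu=\sum m_i^a\eta_i^a$, put $M=\sum m_i^a\check\alpha_i$. Let $m_l$ and $m_s$ be the sums of the $m_i^a$ over long and short $i$. The last formula gives
$$(r-1)|\mu|^2=|M|^2+\sum_{a<b}|m^a-m^b|_A^2.\tag{1.2}$$
Here $|\cdot|_A^2$ is the form with matrix $A$, which is of type $A_{\rm rk}$ when $r>1$. Hence $\Lambda_0$ is even and positive definite.

Extend $\alpha_i\mapsto\beta_i$ to a linear map $\beta$. Define $\varphi(x)\in\mathfrak h$ by $(\varphi(x),\nu)=(x,\beta(\nu))$. By (1.1), $\varphi$ is the identity on $\mathfrak h$, and
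$$\varphi(\Lambda_0)\subset Q^\vee,\qquad\varphi(\Lambda_0^*)\subset P^\vee.$$

**1.2.** Let $\deg x$ be the sum of the $\delta$-coordinates of $x$ in the first basis, and put
$$\Delta(x)=\tfrac12|x|^2-\deg x.$$
Let $\Sigma$ be the monoid generated by the $\eta_i^a$. For $\mu\in\Sigma$, put
$$\theta(\mu)=\tfrac12|\mu|^2-m_s-\kappa\big(\tfrac12|M|^2-m_l-rm_s\big).$$
Define
$$\Xi_i=\Big\{\gamma_i+\sum_{a\in S}\delta_i^a\ :\ S\subset\{1,\dots,r-1\}\Big\}\quad(i\in I_l),\qquad\Xi_j=\{y_j^0,\dots,y_j^{r-1}\}\quad(j\in I_s).$$
On these sets $\Delta=1$.

For $\nu\in Q_+$, let $\Xi(\nu)$ be the set of sums of elements of $\bigcup_i\Xi_i$ that have $\mathrm{wt}=\nu$. Then $\Xi(\nu)\subset\beta(\nu)+\Sigma$, and $\deg\ge0$ on $\Xi(\nu)$. We call
$$\nu=\rho-s_is_j\rho=\alpha_j+\big(1-(\alpha_j,\check\alpha_i)\big)\alpha_i,\qquad i\neq j,$$
a *Serre degree*.

**Lemma 1.2.1.** *Let $0\ne\mu\in\Sigma$.*

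(a) *$\Delta(\mu)\ge2$.*

(b) *$\theta(\mu)$ is either non-constant in $\hbar$ or a positive integer. It equals $1$ exactly when $\mu$ is one of the $\eta_i^a$.*

(c) *$\Delta(\beta_i+\mu)\ge1$, with equality only if $\beta_i+\mu\in\Xi_i$.*

(d) *If $\nu$ is a Serre degree, then $\Delta\ge2$ on $\Xi(\nu)$, except in type $G_2$. There each Serre degree has one exceptional element $x$. It satisfies $\Delta(x)=1$ and $x-\beta(\nu)=\eta_k^1+\eta_k^2$ for some $k$.*

*Proof.* (a) We have $\Delta(\mu)=\frac12|\mu|^2+m_l$. If $m_l=0$, then $\mu$ lies in the span of the $y_j^b$. It is not a root there, since $\mathrm{wt}\,\mu=0$.

(b) If $\theta(\mu)$ is constant, then $\frac12|M|^2=m_l+rm_s$. In that case (1.2) gives $\theta(\mu)\ge(m_l+m_s)/(r-1)$. It remains to exclude $r=3$ with $m_l+m_s=2$. The three possible values of $M$ have $\frac12|M|^2=4,1,12$, whereas $m_l+3m_s=2,4,6$.

(c) Put $x=\beta_i+\mu$. If $i$ is short, then $\Delta(x)=\frac12|x|^2+m_l$. Equality forces $x$ to be a root in the span of the $y_j^b$ with $\mathrm{wt}\,x=\alpha_i$, so $x\in\Xi_i$.

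If $i$ is long, write $x=\gamma_i+\mu'$ with $\mu'=\mu-\sum_a\eta_i^a$. Then $\Delta(x)=1+\frac12|\mu'|^2+m_l(\mu')$. The claim is clear if $m_l(\mu')\ge0$. Otherwise $\mu'=-\sum_{a\in S}\eta_i^a+\mu''$, where $\mu''\in\Sigma$ involves only short indices. (For $r=3$ we use that there is a single long index.) Since $(\eta_i^a,\mu'')\le0$, we get $\Delta(x)\ge1+\frac12|\mu''|^2$.

(d) If $i,j$ are not adjacent, then $\Delta=2$. If both are short, $x$ is a non-zero vector in the span of the $y$'s and is not a root. If both are long and adjacent, then
$$\Delta(2\gamma_i+\gamma_j+a\delta_i^1+b\delta_j^1)=3+a^2-ab+b^2-a-b\ge2.$$
In the mixed case write $x_S=\gamma+\sum_{a\in S}\delta^a$. For $a\ge1$ and $\sum n_b=r+1$ we have
$$\Delta(x_S+x_{S'}+y^0)=3-|S\triangle S'|,\qquad\Delta(x_S+x_{S'}+y^a)\ge3,$$
$$\Delta\Big(x_S+\sum n_by^b\Big)=\sum n_b^2-r-|S|n_0+\sum_{a\in S}n_a.$$
These values are at least $2$, with two exceptions, both for $r=3$ and both of value $1$. The first is $S\sqcup S'=\{1,2\}$. The second is $S=\{1,2\}$ with $(n_0,n_1,n_2)=(2,1,1)$. ∎

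## 2. The semi-infinite complex

**2.1.** Let $(\mathfrak C,d_0)$ be the semi-infinite complex of $\mathfrak n((t))$ with coefficients in $\mathbb V_\hbar$. Its ghosts $b_\alpha$ and $c^\alpha$ have conformal weights $1$ and $0$, and we write $c^i=c^{\alpha_i}$.

We recall the following from [FB, Sect. 15.2]. The $c^\alpha$ and the currents of $\mathfrak b^-$, corrected by ghost terms, freely generate a vertex subalgebra $\mathfrak C_-$. It is a subcomplex in degrees $\ge0$. The inclusion $\mathfrak C_-\to\mathfrak C$ is a quasi-isomorphism, also modulo $\hbar$.

We have $\mathfrak C_-=\bigoplus_{\nu\in Q_+}\mathfrak C_-[\nu]$, where $\mathfrak C_-[\nu]$ has $\mathfrak h$-weight $-\nu$. The part $\pi=\mathfrak C_-[0]$ is a Heisenberg algebra of level $\hbar$, generated by closed currents $u(h)$, $h\in\mathfrak h$.

Modulo $\hbar$, each $a\in\mathfrak z$ is cohomologous to a unique element $\mathsf m(a)\in\pi/\hbar$. Up to the usual sign conventions, $\mathsf m$ is pull-back along the Miura transformation [FG, Theorem 10.8.2 and Proposition 12.4.1].

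Put $\ell(\nu)=\ell(w)$ if $\nu=\rho-w\rho$, and $\ell(\nu)=\infty$ if $\nu$ is not of this form.

**Lemma 2.1.1.** *$H^k(\mathfrak C_-[\nu])=0$ for $k<\ell(\nu)$, both over $\mathsf O$ and modulo $\hbar$.*

*Proof.* By Nakayama's lemma we may put $\hbar=0$. The negative modes of $u$ generate the algebra $B$ of functions on Cartan connections with a simple pole of residue $\nu$. The complex $\mathfrak C_-[\nu]$ consists of free $B$-modules.

For $a\in\mathfrak z$ and $n\ge0$ we have $a_{(n)}=0$, so $\mathsf m(a)_{(n)}$ kills the cohomology. The positive modes of $u$ commute with $B$ and act locally nilpotently. Hence the cohomology is supported on the locus $Y_\nu\subset\operatorname{Spec}B$ where the Miura transform is a regular oper.

By [FG, Proposition 3.5.1], $Y_\nu$ is empty unless $\nu=\rho-w\rho$. In that case [FG, Corollary 3.6.5] identifies $\operatorname{Spec}B$ with
$$\mathrm{Op}^{\rm nilp}\times_{\check{\mathfrak n}/\check B}\tilde{\mathfrak n}^w/\check B.$$
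Here $\tilde{\mathfrak n}^w$ is a vector bundle of rank $\ell(w)$ over a Schubert cell, and $Y_\nu$ is the preimage of its zero section. The map $\mathrm{Op}^{\rm nilp}\to\check{\mathfrak n}/\check B$ is smooth [FG, Lemma 2.8.1]. So $Y_\nu$ is locally cut out by a regular sequence of length $\ell(w)$.

The local cohomology of a free $B$-module along $Y_\nu$ therefore vanishes in degrees below $\ell(w)$. Our complex lies in degrees $\ge0$ and is quasi-isomorphic to its local cohomology along $Y_\nu$. The lemma follows. ∎

In particular $H^1(\mathfrak C_-[\alpha_i])$ is torsion-free. Comparing characters shows that over $\mathsf K$ it is the Fock module generated by $c^i$. Applying $u(h)_{(1)}$ to $Tc^i$ shows that in this module
$$Tc^i=-\hbar^{-1}u(\alpha_i)_{(-1)}c^i.$$

**2.2.** Let $E$ be the lattice vertex algebra of $\Lambda_0$. For $x\in\Lambda_0^*$, let $E[x]$ be the Fock module generated by $e^x$, and let $E_x=\bigoplus_{x'\in x+\Lambda_0}E[x']$. We call the $E[x]$ *sectors*.

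We grade these spaces so that $e^x$ has *weight* $\Delta(x)$. From now on, the unqualified word weight refers to this grading, added to the conformal gradings of $\mathbb V_\hbar$ and $\mathfrak C$. Weights are bounded below, and each weight space has finite rank.

The Frenkel–Kac currents of $\tilde{\mathfrak g}$ restrict to currents of $\mathfrak g$ in $E$, of level one and weight one. The current $e_i^E$ is a combination, with non-zero coefficients, of the $e^x$ with $x\in\Xi_i$ and $\deg x=0$.

As a module over the diagonal currents, $\mathbb V_\hbar\otimes E_x$ is induced from the $\mathfrak g[[t]]$-module $E_x$. It is therefore filtered by Weyl modules $\mathbb V(\lambda)$. On $\mathbb V(\lambda)$ the Sugawara operator $L^{\rm diag}$ has eigenvalues in $c_\lambda+\mathbb Z_{\ge0}$, where
$$c_\lambda=\frac{(\lambda,\lambda+2\rho)}{2(1+\hbar)}.$$
Let $U\subset\mathbb V_\hbar\otimes E$ be the commutant of the diagonal currents.

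The semi-infinite complex for the diagonal action is $\mathfrak C\otimes E_x$, with differential
$$d^\circ=d_0+X^\circ_{(0)},\qquad X^\circ=\sum_{\alpha>0}c^\alpha e_\alpha^E.$$
Filtering by the $\mathfrak h$-weight of $\mathfrak C$ shows that $\mathfrak C_-\otimes E_x$ is a quasi-isomorphic subcomplex.

The currents $J(h)=u(h)+h^E$ are closed and have level $1+\hbar$, which is a unit. Let $\mathfrak D$ be their commutant in $\mathfrak C_-\otimes E$. The part of $\mathfrak C_-\otimes E$ of $\mathfrak h$-weight zero is the tensor product of $\mathfrak D$ with the vacuum module of $J(\mathfrak h)$. The analogous statement holds for $\mathfrak C\otimes E$.

**Lemma 2.2.1.** *The cohomology of $(\mathfrak D,d^\circ)$ lies in degree $0$ and equals $U$.*

*Proof.* Modulo $\hbar$ the eigenvalues of $L^{\rm diag}$ are non-negative, and $0$ occurs only on the generators of the subquotients $\mathbb V(0)$. So the generalized eigenspace for $0$ is killed by $\mathfrak g[[t]]$, and it equals $U$.

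We may replace $\mathfrak D$ by the commutant of $J(\mathfrak h)$ in $\mathfrak C\otimes E$. The sum of the diagonal Sugawara vector and the conformal vector of the ghosts is a cocycle of $\mathfrak h$-weight zero. Apply the facts recalled in Sect. 2.1 to the diagonal currents. They show that this cocycle is cohomologous to an element of weight two in the algebra generated by $J(\mathfrak h)$.

Hence $L^{\rm diag}+L^{\rm gh}$ acts by zero on the cohomology of the commutant. This operator is invertible away from its generalized eigenspace for $0$. That eigenspace is the part of $U\otimes\bigwedge\mathfrak n^*$ of $\mathfrak h$-weight zero, namely $U$. ∎

## 3. Deformation of the differential

**3.1.** Consider the $\mathsf K$-span of the Heisenberg currents of $\pi\otimes E$, with the form given by their operator products. Put
$$p_i=\beta_i-\hbar^{-1}u(\alpha_i),\qquad\text{so that}\qquad\langle p_i,p_j\rangle=(\alpha_i,\alpha_j)/\kappa.$$
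Let $\mathfrak s$ be the span of the $p_i$. Its orthogonal complement consists of the currents $x+u(\varphi(x))$, and it contains $J(\mathfrak h)$.

Let $\mathfrak q$ be the orthogonal complement of $\mathfrak s\oplus J(\mathfrak h)$. By (1.1), the projection of $\eta_i^a$ to $\mathfrak q$ is
$$\eta_i^a+t_ip_i,\qquad t_i=2\kappa/(\alpha_i,\alpha_i).$$
These projections are defined over $\mathsf O$. They form a basis of $\mathfrak q$ whose Gram matrix is invertible over $\mathsf O$.

So the Heisenberg algebra of $\mathfrak q$ has a unique conformal vector $\omega_0$, of the usual quadratic-plus-derivative form, for which each $e^{\eta_i^a}$ has conformal weight $1$. This vector is defined over $\mathsf O$.

For $\mu\in\Sigma$, the $\omega_0$-weight of $e^\mu$ is $\theta(\mu)$. We write $\theta(x)$ for the $\omega_0$-weight of $e^x$ in general. On $\mathfrak C_-[\nu]\otimes E[\beta(\nu)+x]$, the zero modes of $\mathfrak q$ act as they do on $e^x$. So the eigenvalues of $(\omega_0)_{(1)}$ on this space lie in $\theta(x)+\mathbb Z_{\ge0}$.

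**3.2.** Choose units $a_x\in\mathsf O^\times$ for $x\in\Xi_i$, as follows. If $\deg x=0$, let $a_x$ be the coefficient of $e^x$ in $e_i^E$. For $r=2$ the remaining $a_x$ are arbitrary.

For $r=3$ and $i$ long, the vectors $\beta_i,\eta_i^1,\eta_i^2$ have even pairings. We normalize the $e^x$ so that the lattice cocycle is trivial on their span, and we require
$$(1-2\kappa)\,a_{\beta_i}a_{\gamma_i}=(1-\kappa)\,a_{\beta_i+\eta_i^1}a_{\beta_i+\eta_i^2}.\tag{3.1}$$

Put $X_{\alpha_i}=\sum_{x\in\Xi_i}a_xc^ie^x$. Its zero mode defines a derivation
$$S_i:\pi\otimes E\to H^1(\mathfrak C_-[\alpha_i])\otimes E.$$
The term $x=\beta_i$ contributes a multiple of the standard screening operator $S_i^0=\int e^{p_i}$.

**Proposition 3.2.1.** *There is a Virasoro vector*
$$\omega=\omega_0+\sum_{\mu\in\Sigma,\ \Delta(\mu)=2}b_\mu e^\mu,\qquad b_\mu\in\mathsf O,$$
*which is killed by all the $S_i$.*

*Proof.* For $\eta=\eta_i^a$ put
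$$b_\eta=\mp(1-t_i)a_{\beta_i+\eta}/a_{\beta_i},$$
where $\pm$ is the value of the cocycle on $(\beta_i,\eta)$.

By Lemma 1.2.1(a), the equation $\omega_{(1)}\omega=2\omega$ in a sector $\mu\ne0$ reads
$$2(\theta(\mu)-1)b_\mu+\sum_{\mu'+\mu''=\mu}\pm\, b_{\mu'}b_{\mu''}=0.$$
It holds for $\mu=\eta_i^a$. For any other $\mu$ with $\Delta(\mu)=2$, we have $\theta(\mu)-1\equiv1-m_l-m_s\not\equiv0$ modulo $\hbar$. So the equation determines $b_\mu$ recursively.

For $n\ge2$ the products $\omega_{(n)}\omega$ have weight at most $1$. By Lemma 1.2.1(a) they equal those of $\omega_0$. Skew-symmetry then gives $\omega_{(0)}\omega=T\omega$. Thus $\omega$ is a Virasoro vector.

The target of $S_i$ is torsion-free, so we may check $S_i\omega=0$ over $\mathsf K$. Let $v=c^ie^x$. Then $Tv=p_{(-1)}v$ with $p=x-\hbar^{-1}u(\alpha_i)$. Let $p'$ be the projection of $p$ to $\mathfrak q$, and let $\theta$ be the $\omega_0$-weight of $v$. Then
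$$v_{(0)}\omega_0=(\theta p-p')_{(-1)}v,\qquad\qquad v_{(0)}e^\eta=\pm\, p_{(-1)}c^ie^{x+\eta}\quad\text{if }(x,\eta)=-2.$$

We first treat the sectors belonging to $\Xi_i$. In the sector $\beta_i$ we get $0$. In the sector $\beta_i+\eta_i^a$ we get the current
$$\big((1-t_i)a_{\beta_i+\eta_i^a}\pm a_{\beta_i}b_{\eta_i^a}\big)p_i,$$
applied to the lowest vector, and this current is zero. For $r=3$ and $i$ long there is also the sector $\gamma_i=\beta_i+\eta_i^1+\eta_i^2$. There $\theta=2-2\kappa$, and $\Delta(\eta_i^1+\eta_i^2)=4$. We get the current
$$\Big((1-2\kappa)a_{\gamma_i}-(1-\kappa)\frac{a_{\beta_i+\eta_i^1}a_{\beta_i+\eta_i^2}}{a_{\beta_i}}\Big)(2p_i+\eta_i^1+\eta_i^2),$$
which vanishes by (3.1).

Suppose $S_i\omega\neq0$. Let $\beta_i+\mu$ be a sector in which it is non-zero, with $\mu\in\Sigma$ minimal. By Lemma 1.2.1(c) we have $\Delta(\beta_i+\mu)=2$, so the component is a multiple of $c^ie^{\beta_i+\mu}$. Applying $S_i$ to $\omega_{(1)}\omega=2\omega$ and taking this component gives $\theta(\mu)=1$. Hence $\mu=\eta_j^a$ by Lemma 1.2.1(b). But $\Delta(\beta_i+\eta_j^a)=3-(\alpha_i,\check\alpha_j)$ is never $2$. ∎

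**3.3.** Let $\mathfrak L$ be the weight one part of $\mathfrak D/T\mathfrak D$. It is a differential graded Lie algebra of finite rank, and it acts on each $\mathfrak C_-\otimes E_x$ by zero modes.

**Proposition 3.3.1.** *The elements $X_{\alpha_i}$ extend to an element $X=\sum_{\nu\ne0}X_\nu\in\mathfrak L^1$, with $X_\nu$ in the sectors $\Xi(\nu)$, such that $d=d_0+X_{(0)}$ is a differential. Moreover*
$$d=g\,d^\circ g^{-1},\qquad g=\exp(Y_{(0)}),$$
*for some $Y\in\mathfrak L^0$ whose components all have $\deg>0$.*

*Proof.* We solve the equation $d_0X+\frac12[X,X]=0$ by induction on the height of $\nu$. In the sectors with $\deg=0$ we take the components of $X^\circ$. This is consistent because $\deg\ge0$ on each $\Xi(\nu)$.

The obstruction $o_\nu$ to defining $X_\nu$ is a class in $H^2(\mathfrak L,d_0)$, lying in sectors $x\in\Xi(\nu)$. For $x\ne0$, the operator $T$ is injective on $N\otimes E[x]$ for any $\mathsf O[T]$-module $N$; one sees this from the top component in $E[x]$. In particular $T$ is injective on $H^3(\mathfrak C_-[\nu])\otimes E[x]$.

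By the long exact sequence of $T$, the class $o_\nu$ therefore comes from the weight one part of $H^2(\mathfrak C_-[\nu])\otimes E[x]$. By Lemma 2.1.1 it vanishes unless $\nu$ is a Serre degree. By Lemma 1.2.1(d) it vanishes in those degrees too, except possibly in the exceptional sectors of type $G_2$.

In such a sector $x=\beta(\nu)+\mu$, the obstruction $o_\nu$ lies in the free module $H^2(\mathfrak n,\mathsf O)\otimes e^x$. Let $d'$ be the derivation constructed so far. Its square vanishes in heights below that of $\nu$, and equals $(o_\nu)_{(0)}$ in degree $\nu$. By Proposition 3.2.1 and Lemma 2.1.1, $\omega$ extends to an element that is $d'$-closed in those lower heights. Applying $d'^2$ to this element shows that $(o_\nu)_{(0)}\omega$ is $d_0$-exact.

The component of $(o_\nu)_{(0)}\omega$ in the sector $x$ is
$$\theta(\mu)\,To_\nu-(\omega_0)_{(0)}o_\nu.$$
Apply $\xi_{(1)}$ with $\xi\in\mathfrak q$. We obtain $(\theta(\mu)-1)\,\xi_{(0)}o_\nu=0$ in cohomology. Now $\theta(\mu)\ne1$ by Lemma 1.2.1(b), and $\mu$ has non-zero projection to $\mathfrak q$. So $o_\nu=0$, and $X$ exists.

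The difference $X-X^\circ$ has $\deg>0$, while $d^\circ$ preserves $\deg$. By Lemma 2.2.1 and the long exact sequence of $T$, we have $H^1(\mathfrak L,d^\circ)=0$. The lowest component of $X-X^\circ$ is $d^\circ$-closed, hence exact, and a gauge transformation removes it. Only finitely many values of $\deg$ occur in a given weight. So the process terminates, and the exponentials are finite sums on each vector. ∎

**Corollary 3.3.2.** *Applying $g$ and projecting to $\mathfrak C_-[0]$ defines injections*
$$\iota:H^0(\mathfrak C\otimes E_x,d^\circ)\hookrightarrow\pi\otimes E_x,$$
*compatible with vertex operations. The map $\iota$ identifies $U$ with the part of $\bigcap_i\ker S_i$ that commutes with $J(\mathfrak h)$. Modulo $\hbar$, it sends $a\in\mathfrak z$ to $\mathsf m(a)$.*

*Proof.* We apply Lemma 2.1.1 height by height. The vanishing of $H^0(\mathfrak C_-[\nu])$ for $\nu\ne0$ shows that a $d$-cocycle is determined by its projection. The vanishing of $H^1(\mathfrak C_-[\nu])$ for non-simple $\nu\neq0$ shows that every element of $\bigcap\ker S_i$ extends to a cocycle. Such a cocycle can be chosen in the sectors dictated by the grading. Since $g$ fixes $J(\mathfrak h)$, Lemma 2.2.1 gives the description of $U$.

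Modulo $\hbar$, the element $a$ is cohomologous to a cocycle in $\mathfrak C_-\otimes E$ with projection $\mathsf m(a)$. This projection is central in $(\pi/\hbar)\otimes E$, so $g$ does not change it. ∎

## 4. The algebra $W$

**4.1.** By Corollary 3.3.2 we may regard $\omega$ as a Virasoro vector in $U$. Let $W$ be its commutant in $U$, and put
$$L=L^{\rm diag}+\omega_{(1)}.$$
The operator $L$ commutes with the modes of $W$. If $r=1$, then $\omega=0$ and $W=U$.

**Theorem 4.1.1.**

(1) *The character of each generalized eigenspace of $L$ on $\mathbb V_{\rm crit}\otimes E_x$ is $\operatorname{ch}\mathfrak z$ times a finite sum of powers of $q$.*

(2) *$W/\hbar W=\mathfrak z$.*

(3) *$\iota(W)$ lies in the sectors $\mu\in\Sigma$, and its component in the sector $0$ lies in the Heisenberg algebra of $\mathfrak s$.*

**4.2. Proof of (1).** Over $\mathsf K$ the level is generic. Hence $\mathbb V_\hbar\otimes E_x=\bigoplus_\lambda\mathbb V(\lambda)\otimes M_\lambda$, where $M_\lambda$ is the space of singular vectors of highest weight $\lambda$. We compute characters in which $q$ records the weight and $\tau$ records the eigenvalue of $\omega_{(1)}$. Write $(q)=\prod_{n\ge1}(1-q^n)$.

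By the Weyl character formula, the part of $\mathfrak C\otimes E_x$ of dominant $\mathfrak h$-weight $\lambda$ has Euler characteristic $(q)^{-\mathrm{rk}}\operatorname{ch}M_\lambda$.

We compute it again using $(\mathfrak C_-\otimes E_x,d)$. There $\omega_{(1)}$ is triangular, with diagonal part $(\omega_0)_{(1)}$. The Euler characteristic of $\mathfrak C_-$ is $(q)^{-\mathrm{rk}}\sum_w(-1)^{\ell(w)}e^{w\rho-\rho}$. For $\nu=\rho-w\rho$, (1.1) gives
$$\Delta(x'+\beta(\nu))=\Delta(x')+(\nu,\varphi(x')+\check\rho).$$
Therefore
$$\operatorname{ch}M_\lambda=\sum_{\substack{x'\in x+\Lambda_0\\ \mathrm{wt}\,x'=\lambda}}\frac{q^{\Delta(x')}\tau^{\theta(x')}}{(q\tau)^{(r-1)\mathrm{rk}}}\cdot\frac{\sum_w(-1)^{\ell(w)}q^{(\rho-w\rho,\ \varphi(x')+\check\rho)}}{(q)^{\mathrm{rk}}}.$$

For $\varphi(x')=0$, the last factor is $\operatorname{ch}\mathfrak z$. In general it is $\operatorname{ch}\mathfrak z$ times a Laurent polynomial, by the Weyl character formula for $\check{\mathfrak g}$.

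The term $x'$ contributes eigenvalues of $L$ in $c_{\mathrm{wt}\,x'}+\theta(x')+\mathbb Z_{\ge0}$. Modulo $\hbar$, the number $c_{\mathrm{wt}\,x'}+\theta(x')$ is $\frac12|x'|^2$ plus a linear function of $x'$. So only finitely many terms contribute to a given eigenvalue. ∎

**4.3. Proof of (2) and (3).** Since $W$ is saturated in $\mathbb V_\hbar\otimes E$, the quotient $W/\hbar W$ embeds in $\mathbb V_{\rm crit}\otimes E$. It lies in the generalized eigenspace $N_0$ of $L$ for the eigenvalue $0$.

The module $\mathbb V_{\rm crit}$ is flat over $\mathfrak z$ [FG, Lemma 7.2.2], hence free, being graded. So (1) shows that $N_0$ is finitely generated over $\mathfrak z$.

Thus, for each $v\in\mathbb V_{\rm crit}\otimes E$, there is an $n_0$ such that $y_{(n)}v=0$ for all $y\in W/\hbar W$ and $n\ge n_0$. Since $W$ is stable under $T$ and $(Ty)_{(n)}=-ny_{(n-1)}$, we can lower $n_0$ to $0$. Hence $W/\hbar W$ is central, and so it is contained in $\mathfrak z$.

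It now suffices to construct, over $\mathsf K$, a subspace of $W$ that satisfies (3) and has character $\operatorname{ch}\mathfrak z$. Restrict $S=(S_i)$ to the vectors that commute with $J(\mathfrak h)$ and lie in the sectors $\Sigma$. Its values lie in the sectors $\beta_i+\Sigma$.

The operator $\omega_{(1)}$ commutes with $S$. By Lemma 1.2.1(b), its diagonal part does not have the eigenvalue $0$ in any sector with $\mu\ne0$. So projection to $\mu=0$ is an isomorphism on generalized kernels, in both the source and the target. It identifies the generalized kernel of $\omega_{(1)}$ in $\ker S$ with $\bigcap\ker S_i^0$, taken in the Heisenberg algebra of $\mathfrak s$.

This intersection is the principal $W$-algebra of $\mathfrak g$ at the generic shifted level $\kappa$. Its character is $\operatorname{ch}\mathfrak z$ [FB, Sects. 15.1 and 15.4].

Let $v$ lie in this generalized kernel. We claim that $\omega_{(0)}v=0$. This vector lies in $\ker S$, has generalized eigenvalue $1$, and has no component in the sector $0$. By Lemma 1.2.1(b), a minimal non-zero component would lie in a sector $\eta_i^a$ and be killed by $S_i^0$.

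On that sector $S_i^0$ acts only through the Fock module of $\mathfrak s$, by
$$\operatorname{Res}_z\ z^{-2}\exp\Big(\sum_{n>0}(p_i)_{(-n)}z^n/n\Big)\exp\Big(-\sum_{n>0}(p_i)_{(n)}z^{-n}/n\Big).$$
In the basis of monomials in the $(p_j)_{(-n)}$, this operator is polynomial in $1/\kappa$. At $1/\kappa=0$ it is multiplication by $(p_i)_{(-1)}$. So it is injective over $\mathsf K$, which proves the claim.

By the Virasoro relations, $\omega_{(0)}v=0$ implies $\omega_{(n)}v=0$ for all $n\ge0$. Thus $v\in W$. ∎

# Part II. Descent

In Sect. 5 we use $W$ to integrate the isomonodromy algebroid, and prove Main Theorem 0.2.1. In Sect. 6 we pass to categories of modules, and prove Main Theorem 0.1.1.

## 5. Horizontal sections

**5.1.** Let $H$ be the simply connected cover of $\check G$. Let $e,2\rho,f$ be a principal $\mathfrak{sl}_2$-triple in $\check{\mathfrak g}$, and let $e_1=e,\dots,e_{\rm rk}$ be a homogeneous basis of $\ker\operatorname{ad}e$. An oper has a unique representative $\partial+\mathsf A$ with $\mathsf A=f+\sum v_ie_i$. The algebra $\mathfrak z$ is freely generated by the derivatives of the $v_i$.

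Let $\mathcal O=\mathfrak z\otimes\mathrm{Fun}(H)$, with the derivation given by $\partial\mathsf g=-\mathsf A\mathsf g$ on the tautological point $\mathsf g\in H(\mathcal O)$. This is the algebra of functions on pairs consisting of a regular oper and a horizontal section $\mathsf g(z)$. The group $H$ acts on it by right translations. The invariants of the center of $H$ form $\mathrm{Fun}(\sigma_{\rm univ})$.

The $H$-invariant derivations of $\mathcal O$ form the Atiyah algebroid
$$\mathfrak a=\operatorname{Der}(\mathfrak z)\ltimes(\mathfrak z\otimes\check{\mathfrak g}).$$

The deformation $\mathbb V_\hbar$ gives $\mathfrak z$ a Poisson vertex algebra structure, with operations $a_{[n]}b$ for $n\ge0$. By the Feigin–Frenkel theorem it is the Drinfeld–Sokolov structure. The Hamiltonian $\operatorname{Res}z^na$ thus acts by $\delta\mathsf A=[\partial+\mathsf A,\mathsf Y]$, where $\mathsf Y$ is its gradient. The formula $\delta\mathsf g=-\mathsf Y\mathsf g$ lifts this flow to an element $a_{[n]}\in\mathfrak a$.

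We use the identification of $\mathfrak a$ with the conormal algebroid of regular opers ([BD]; see [FG, Proposition 4.4.3, Theorem 7.4.2 and Corollary 8.3.1]). It says two things. First, every element of $\mathfrak a$ is uniquely a possibly infinite sum $\sum c_{i,n}(v_i)_{[n]}$ with $c_{i,n}\in\mathfrak z$. Second,
$$\begin{gathered}(Ta)_{[n]}=-na_{[n-1]},\qquad(ab)_{[n]}=\sum_{j\ge0}\frac{(T^ja)\,b_{[n+j]}+(T^jb)\,a_{[n+j]}}{j!},\\ [a_{[m]},b_{[n]}]=\sum_{j\ge0}\binom mj(a_{[j]}b)_{[m+n-j]}.\end{gathered}\tag{5.1}$$

For a suitable multiple $v$ of $v_1$, the gradients for $n=0$ and $n=1$ are $\mathsf A$ and $z\mathsf A-\rho$. Hence $v_{[0]}=\partial$. Also $v_{[1]}$ is the sum of the Euler field of $\mathfrak z$ and a constant element of $\check{\mathfrak g}$.

It follows that $[\partial,a_{[n]}]=-na_{[n-1]}$ on $\mathcal O$. It also follows that $\mathfrak a$ is graded, with the coordinate vector fields of $\mathfrak z$ in negative degrees.

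Let $N$ be a graded $\mathfrak z$-module, bounded below. Suppose it has homogeneous operators $a_{[n]}$ satisfying (5.1) and the Leibniz rule. Then $\mathfrak a$ acts on $N$, and the coordinate vector fields act locally nilpotently. Taylor's formula gives
$$N=\mathfrak z\otimes N^\flat,\tag{5.2}$$
where $N^\flat$ is their joint kernel. The constant subalgebra $\check{\mathfrak g}\subset\mathfrak a$ acts on $N^\flat$.

**5.2.** For $a\in\mathfrak z$, choose a lift $\tilde a\in W$, which exists by Theorem 4.1.1(2). For $n\ge0$, the operator $\tilde a_{(n)}$ on $\mathbb V_\hbar\otimes E_x$ is divisible by $\hbar$. Put
$$a_{[n]}=\hbar^{-1}\tilde a_{(n)}\bmod\hbar.$$
This does not depend on the lift, because every element of $W$ is central modulo $\hbar$.

On $\mathfrak z$ these operators are the Poisson operations. Indeed, $\tilde a$ differs from a lift in $\mathbb V_\hbar$ by a multiple of $\hbar$, and $\mathfrak z$ is central.

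Dividing the vertex algebra identities by the appropriate power of $\hbar$ gives (5.1) and
$$[a_{[m]},v_{(n)}]=\sum_{j\ge0}\binom mj(a_{[j]}v)_{(m+n-j)}.\tag{5.3}$$
The identity (5.3) includes the Leibniz rule. So (5.2) applies to $\mathbb V_{\rm crit}\otimes E_x$.

The $a_{[n]}$ commute with the diagonal currents and with $L$. By Theorem 4.1.1(1), the generalized eigenspaces of $L$ on $(\mathbb V_{\rm crit}\otimes E_x)^\flat$ are finite-dimensional. Hence the action of $\check{\mathfrak g}$ on this space integrates to $H$.

**Lemma 5.2.1.** *There is a sign $\epsilon$, independent of $x$, such that the center of $H$ acts on $(\mathbb V_{\rm crit}\otimes E_x)^\flat$ by the class of $\epsilon\varphi(x)$ in $P^\vee/Q^\vee$.*

*Proof.* Let $N$ be a generalized eigenspace of $L$ in $\mathbb V_\hbar\otimes E_x$, and let $N'=\pi\otimes E_x$. Consider the operators $\tilde a_{(n)}$ for $n<0$ and $\hbar^{-1}\tilde a_{(n)}$ for $n\ge0$. They act on $N$, and by Corollary 3.3.2 they act on $N'$. By Nakayama's lemma, $N$ is finitely generated over them.

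Over $\mathsf K$, the module $N$ is a finite direct sum of $W$-submodules of the spaces $M_\lambda$. Singular vectors define non-zero classes in $H^0$, so $\iota$ embeds each $M_\lambda$ in $N'\otimes\mathsf K$. After clearing denominators, $N$ embeds in some $N'^{\oplus k}$. The filtration by the submodules $N\cap\hbar^jN'^{\oplus k}$ shows that every simple $\mathfrak a$-subquotient of $N/\hbar$ is a subquotient of $N'/\hbar$.

By Theorem 4.1.1(3), the action on $N'$ is triangular with respect to sectors. Its diagonal part acts through the currents $\hbar p_i$, which reduce to $-u(\alpha_i)$. On the sector $x'$ their zero modes are $\hbar(\varphi(x'),\alpha_i)$.

So $N'/\hbar$ is filtered by sums of modules $(\pi/\hbar)\cdot\psi$. On such a module the Hamiltonian $\Phi=\operatorname{Res}z^n\mathsf m(a)$ acts by
$$\delta u=\partial\Big(\frac{\delta\Phi}{\delta u}\Big),\qquad\delta\psi=\pm\Big(\varphi(x'),\frac{\delta\Phi}{\delta u}(0)\Big)\psi.$$

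Now consider the Miura gauge $\mathsf A=f+u$, with $\mathsf g$ in the Borel subgroup $\check B^-$ of $H$. There the gradient $\mathsf Y$ lies in $\check{\mathfrak b}^-$, and its Cartan component is $\delta\Phi/\delta u$. The formulas above therefore describe the action of $\mathfrak a$ on those functions on $\operatorname{Spec}\mathfrak z\times\check N\check B^-$ that transform under right translation by $\check B^-$ through the character $\pm\varphi(x')$.

The space $(\cdot)^\flat$ of this module is a dual Verma module. Its weights lie in $\epsilon\varphi(x')+Q^\vee$, where the sign $\epsilon$ depends only on our conventions. Since $\varphi(\Lambda_0)\subset Q^\vee$, the lemma follows. ∎

**5.3.** We now choose $F$. Put $k=2|P/Q|-1$. Let $\Gamma$ be the sum of $k$ copies of the root lattice of the simply laced algebra associated with $\check{\mathfrak g}$ as in Sect. 1.1.

The vertex algebra of $\Gamma$ contains diagonal currents $K$ of $\check{\mathfrak g}$, of level $k$. Their Cartan part is a map $j:\mathfrak h^*\to\Gamma\otimes\mathbb C$ satisfying $(j\lambda,j\lambda')=kr(\lambda,\lambda')$ and $(jP,\Gamma)\subset\mathbb Z$.

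Adjoin to $\Lambda_0\oplus\Gamma$ the vectors $\beta(\lambda)+j\lambda$ for $\lambda\in P$. They pair integrally with $\Lambda_0\oplus\Gamma$. Their mutual pairings $2|P/Q|\,r(\lambda,\lambda')$ are even, because $rQ\subset Q^\vee$. So we obtain a positive definite even lattice.

Embed it in a positive definite even unimodular lattice [Ni, Corollary 1.12.3], and let $F$ be the vertex algebra of the latter. As an $E$-module,
$$F=\bigoplus_{x\in\Lambda_0^*/\Lambda_0}E_x\otimes F_x.$$
The currents $K$ act on the factors $F_x$, and their zero modes integrate to an action $\mathsf b$ of $H$.

Because of the adjoined vectors, the center of $H$ acts on $F_x$ by $-\varphi(x)$. After composing $K$ with a Chevalley involution if necessary, we may assume that it acts by $-\epsilon\varphi(x)$.

**5.4.** Put $\mathcal V=\mathbb V_{\rm crit}\otimes F$. Since $W\subset\mathbb V_\hbar\otimes F$, the operators $a_{[n]}$ act on $\mathcal V$ and satisfy (5.3). They satisfy (5.3) on $\mathcal O$ as well, since they are derivations with $[\partial,a_{[n]}]=-na_{[n-1]}$. They therefore act on the vertex algebra $\mathcal O\otimes_{\mathfrak z}\mathcal V$, and (5.3) holds there.

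Let $\mathcal A\subset\mathcal O\otimes_{\mathfrak z}\mathcal V$ be their joint kernel. By (5.3) it is a vertex subalgebra. It is stable under the right action of $H$ on $\mathcal O$; denote the resulting action on $\mathcal A$ by $\mathsf a$. The diagonal currents of $\mathfrak g$ and the currents $K$ are $\mathsf a$-invariant elements of $\mathcal A$.

**Proposition 5.4.1.** *The multiplication map $\mathcal O\otimes\mathcal A\to\mathcal O\otimes_{\mathfrak z}\mathcal V$ is an $H$-equivariant isomorphism of vertex algebras, and $\mathcal A\simeq\mathcal V^\flat$ as an $H$-module. In particular $(\mathcal O\otimes\mathcal A)^H=\mathcal V$.*

*Proof.* The map is a homomorphism because $\mathcal O$ is central. By (5.2), its target is $\mathfrak z\otimes\mathrm{Fun}(H)\otimes\mathcal V^\flat$. The coordinate vector fields cut out $\mathrm{Fun}(H)\otimes\mathcal V^\flat$. In this space the invariants of $\check{\mathfrak g}$ are the functions $\mathsf g\mapsto\mathsf g\cdot v$ with $v\in\mathcal V^\flat$. They form a free set of generators over $\mathrm{Fun}(H)$ as $v$ runs over a basis. ∎

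**5.5.** We need the following standard fact.

**Lemma 5.5.1.** *Let $\mathcal B$ be a vertex algebra with currents of the Lie algebra of a connected algebraic group $G'$, whose non-negative modes integrate to $G'[[\xi]]$. Let $S$ be a differential algebra mapping to the center of $\mathcal B$, and let $g\in G'(S)$. Then the $S$-linear action of $\hat g=e^{\xi\partial}g\in G'(S[[\xi]])$ is an automorphism of $\mathcal B$.*

*Proof.* For $\gamma\in G'[[\xi]]$ we have
$$\gamma\,Y(v,z)\,\gamma^{-1}=Y(\gamma(z+\xi)v,z).$$
The infinitesimal form of this identity is the commutator formula, and the group is connected. Thus the coaction $\mathcal B\to\mathrm{Fun}(G'[[\xi]])\otimes\mathcal B$ is a homomorphism of vertex algebras.

The operator $\hat g$ is the composition of this coaction with two further homomorphisms. The first is induced by the differential map $\mathrm{Fun}(G'[[\xi]])\to S$ defined by $g$. The second is multiplication $S\otimes\mathcal B\to\mathcal B$. The inverse of $\hat g$ is given by $g^{-1}$. ∎

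**5.6. Proof of Main Theorem 0.2.1.** The actions $\mathsf a$ and $\mathsf b$ of $H$ on $\mathcal A$ commute. By Lemma 5.2.1 and Sect. 5.3, their product is trivial on the center of $H$. We give $\mathcal A$ this action of $\check G$. It fixes the diagonal currents of $\mathfrak g$, whose non-negative modes act integrably.

Apply Lemma 5.5.1 to the currents $K$ in $\mathcal O\otimes\mathcal A$ and to the tautological point $\mathsf g\in H(\mathcal O)$. We obtain an automorphism $\hat{\mathsf g}$, which fixes $\mathcal O$ and the diagonal currents of $\mathfrak g$.

Let $R_h$ denote right translation on $\mathcal O$ by $h\in H$. Then $R_h\hat{\mathsf g}R_h^{-1}=\hat{\mathsf g}\,\mathsf b(h)$, and $\hat{\mathsf g}$ commutes with $\mathsf a(h)$. So $\hat{\mathsf g}$ maps the invariants of the operators $R_h\mathsf a(h)\mathsf b(h)$ isomorphically onto the invariants of the operators $R_h\mathsf a(h)$. The former are $\mathcal A_{\sigma_{\rm univ}}$. The latter are $\mathbb V_{\rm crit}\otimes F$, by Proposition 5.4.1. ∎

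## 6. The category over local systems

**6.1.** Let $R$ be a commutative algebra, and let $S=R((t))$ with the derivation $\partial_t$. Let $\mathcal B$ be a vertex algebra with a homomorphism from $S$ to its center. A *module at the puncture* is a $\mathcal B$-module $N$, with no grading assumed, such that
$$Y(s,z)=s(z)\qquad\text{for all }s\in S.$$
Here $N$ is an $R$-module through the constant fields. These modules form an $R$-linear abelian category $\mathcal B\text{-mod}_0$.

For a $\check G$-torsor with connection $\sigma$ on $\operatorname{Spec}S$, define
$$\mathcal C_\sigma=\mathcal A_\sigma\text{-mod}_0.$$
This is functorial in isomorphisms of $\sigma$.

Let $R\to R'$ be a homomorphism, put $S'=R'((t))$, and let $\sigma'$ be the induced torsor. Since $\check G$ is reductive, $\mathcal A_{\sigma'}=S'\otimes_S\mathcal A_\sigma$. A module over this algebra is a pair of commuting module structures over $S'$ and $\mathcal A_\sigma$ that agree on $S$.

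Hence $\mathcal C_{\sigma'}$ is the category of objects of $\mathcal C_\sigma$ with an action of $R'$ extending that of $R$. This is the base change property, so $\mathcal C$ is a category over $\mathrm{LocSys}_{\check G}(D^\times)$.

**6.2.** By [Do] and [DLM], every module over the vertex algebra $F$ of a positive definite even unimodular lattice is a direct sum of copies of $F$.

**Lemma 6.2.1.** *For $\mathcal B$ as above, $N\mapsto N\otimes F$ is an equivalence $\mathcal B\text{-mod}_0\simeq(\mathcal B\otimes F)\text{-mod}_0$.*

*Proof.* A module $N'$ over $\mathcal B\otimes F$ equals $\operatorname{Hom}_F(F,N')\otimes F$. The modes of $\mathcal B$ commute with those of $F$, so they act on the first factor. This gives the inverse functor. ∎

An $R$-point $\chi$ of $\mathrm{Op}(D^\times)$ is the same as a differential homomorphism $\mathfrak z\to S$. The torsor $\sigma(\chi)$ is the corresponding base change of $\sigma_{\rm univ}$. Put $\mathbb V_\chi=S\otimes_{\mathfrak z}\mathbb V_{\rm crit}$.

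A module at the puncture over $\mathbb V_\chi$ is an $R$-module with a commuting discrete action of $\hat{\mathfrak g}_{\rm crit}$, such that $Y(a,z)=\chi(a)(z)$ for all $a\in\mathfrak z$. In other words,
$$\mathbb V_\chi\text{-mod}_0=\hat{\mathfrak g}_{\rm crit}\text{-mod}_\chi.$$

Main Theorem 0.2.1 gives $\mathbb V_\chi\otimes F\simeq\mathcal A_{\sigma(\chi)}$. By Lemma 6.2.1 we obtain equivalences
$$\hat{\mathfrak g}_{\rm crit}\text{-mod}_\chi\ \xrightarrow{\ \sim\ }\ \mathcal C_{\sigma(\chi)},\qquad N\mapsto N\otimes F,\tag{6.1}$$
which are compatible with base change.

**6.3. Proof of Main Theorem 0.1.1.** It remains to define the action of $G((t))$ and to check that (6.1) respects it.

By Lemma 5.5.1, each $g\in G(S)$ defines an automorphism $\hat g$ of $\mathcal A_\sigma$. Twisting by $\hat g$ gives functors $N\mapsto{}^gN$ on $\mathcal C_\sigma$. They are compatible with products in $G(S)$, with base change, and with isomorphisms of $\sigma$.

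Let $g=1+\varepsilon y$, with $y\in\mathfrak g\otimes S$ and $\varepsilon^2=0$. Then $\hat g=1+\varepsilon J^y_{(0)}$, where $J^y\in\mathcal A_\sigma$ is the corresponding current. Conjugation by $1+\varepsilon\operatorname{Res}_zY(J^y,z)$ therefore implements the twist on any module.

These residues define an action of $\hat{\mathfrak g}$ at the critical level plus one, and the automorphisms $\hat g$ transform them by the adjoint action. So we have a Harish-Chandra action on $\mathcal C$ at that level. The same construction for $\mathbb V_\chi$ is the usual action on $\hat{\mathfrak g}_{\rm crit}\text{-mod}_\chi$.

Applied to $S\otimes F$, the construction gives an action of level one on $(S\otimes F)\text{-mod}_0$. By Lemma 6.2.1 this category is that of $R$-modules. Hence
$${}^g(R\otimes F)=\mathcal L_g\otimes F$$
for invertible $R$-modules $\mathcal L_g$. They come with associative isomorphisms $\mathcal L_{gg'}\simeq\mathcal L_g\otimes\mathcal L_{g'}$, and with infinitesimal trivializations of level one. Therefore
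$$g*N=\mathcal L_g^{-1}\otimes_R{}^gN$$
defines a Harish-Chandra action of $G((t))$ on $\mathcal C$ at the critical level.

Under the isomorphism $\mathcal A_{\sigma(\chi)}\simeq\mathbb V_\chi\otimes F$, the currents of $\mathcal A$ become the diagonal currents. So $\hat g$ becomes the tensor product of the automorphisms of the two factors. It follows that
$$g*(N\otimes F)\simeq({}^gN)\otimes F,$$
compatibly with products.

The infinitesimal trivializations agree as well. The contribution of $F$ to the diagonal current cancels against the trivialization of $\mathcal L_g$, which leaves the action of $\hat{\mathfrak g}_{\rm crit}$ on $N$. Thus (6.1) is equivariant. ∎

Corollary 0.1.2 follows by composing (6.1) with the equivalences $\mathcal C_\sigma\simeq\mathcal C_{\sigma'}$ induced by isomorphisms $\sigma\simeq\sigma'$.
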